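\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\haus}{\mathcal{H}}
\newcommand{\graph}{\mathrm{graph}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Weiss density and the least area of capillary cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chodosh, Edelen and Li showed that the Weiss energy of the one-phase Bernoulli problem is the small-angle limit of the capillary area density. We realize this limit inside Minkowski space, and use it to extend the Solomon--Yau theorem to capillary cones: a non-flat minimal capillary cone of any contact angle has at least half the area of the smallest Clifford cone, and this constant is attained. At angle zero we find that every non-flat homogeneous solution of the one-phase problem, in any dimension, is positive on more than $1/\sqrt2$ of the unit sphere.
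\end{abstract}

\maketitle

\section{Introduction}

We study how small the density of a singularity can be in the capillary problem and in the one-phase Bernoulli problem. For minimal hypersurfaces without boundary this is the Solomon--Yau problem, solved in $\bS^3$ by Marques--Neves \cite{MN} and recently in all dimensions in \cite{OAI} (see \cite{IW} for earlier bounds on minimizing cones). The corresponding question was raised by Zhu \cite[Question 1.1]{Zhu} for capillary surfaces, and by Firester--Tsiamis--Zhao \cite[Section 1.1]{FTZ} for one-phase cones. In general dimension the known lower bounds come from compactness and $\eps$-regularity, and exceed the flat value by an unspecified dimensional constant \cite{CEL2,VeBook}. Here we determine the least area and the least normalized density among non-flat capillary cones of all angles, and we prove a one-phase density gap that is independent of the dimension. Our starting point is the idea of Chodosh--Edelen--Li \cite{CEL2} that the Weiss energy is the capillary density at angle zero.

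Let $n\ge3$ and $\R^{n+1}_+=\{(x,h)\in\R^n\times\R:h>0\}$, and call $\R^n\equiv\del\R^{n+1}_+$ the wall. A domain $\Omega\subset\R^{n+1}_+$ has an interface $M=\del\Omega\cap\R^{n+1}_+$ and a wet region $S=\del\Omega\cap\R^n$. Its capillary energy and density ratios are
\[
\cA^\theta(\Omega)=\haus^n(M)-\cos\theta\,\haus^n(S),\qquad
\Theta_V(x,r)=\frac{\|V\|(B_r(x))}{\omega_nr^n},
\]
where $V=[M]-\cos\theta[S]$ and $\|V\|$ is its signed mass. We call a dilation-invariant $\Omega$ a \emph{regular capillary cone} of angle $\theta$ if $\overline M\setminus\{0\}$ is a non-empty smooth embedded minimal hypersurface, which meets the wall exactly along its boundary, has $\Omega$ on one side, and makes the angle $\theta$ with the wall inside $\Omega$. No stability is assumed. The cone is \emph{flat} if $M$ is a half-hyperplane, and then $\Theta_V(0)=(1-\cos\theta)/2$.

The Alt--Caffarelli functional and the Weiss energy of a function $v\ge0$ on $\R^n$ are
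\[
J(v)=\int_{\{v>0\}}(|Dv|^2+1),\qquad
W_v(x,r)=\frac1{r^n}\int_{\{v>0\}\cap B_r(x)}(|Dv|^2+1)-\frac1{r^{n+1}}\int_{\del B_r(x)}v^2 .
\]
By a \emph{one-phase cone} we mean a continuous, one-homogeneous $v\ge0$, $v\not\equiv0$, which is harmonic in $\{v>0\}$ and satisfies $|Dv|=1$ on $\del\{v>0\}\setminus\{0\}$ in the viscosity sense. That is, if $\psi$ is smooth and vanishes at such a point $x$, then
\begin{equation}\label{eqn:visc}
v\le\psi_+\text{ near }x\implies|D\psi(x)|\ge1,\qquad
v\ge\psi\text{ near }x\implies|D\psi(x)|\le1 .
\end{equation}
This includes the classical homogeneous solutions, and all non-zero homogeneous minimizers of $J$ \cite[Proposition 7.1]{VeBook}. For such $v$ we have $W_v(0,r)=|\{v>0\}\cap B_1|$. The cone is \emph{flat} if $v=(\eta\cdot x)_+$ with $|\eta|=1$.

For minimizers, $\Theta_V(x,r)$ and $W_v(x,r)$ increase with $r$ when $x\in\R^n$, and we write $\Theta_V(x)$, $W_v(x)$ for their limits as $r\to0$. By \cite[Theorem 1.1]{CEL2}, if $\theta_i\to0$ and the graphing functions $u_i$ of smooth $\cA^{\theta_i}$-minimizers satisfy $\theta_i^{-1}u_i\to v$, then for wall points $x_i\to x$,
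\begin{equation}\label{eqn:cel}
\frac{\Theta_{V_i}(x_i,r)}{1-\cos\theta_i}\to\frac{W_v(x,r)}{\omega_n}.
\end{equation}
We will bound both sides of \eqref{eqn:cel} from below by the same constant. Write $\sigma_k=\haus^k(\bS^k)$, and let
\[
\Lambda_n=\frac1{\sigma_{n-1}}\min_{\substack{j+k=n-1\\ j,k\ge1}}
\haus^{n-1}\Big(\bS^j\big(\sqrt{j/(n-1)}\big)\times\bS^k\big(\sqrt{k/(n-1)}\big)\Big)
\]
be the least density of a Clifford cone in $\R^{n+1}$. The density of the $(j,k)$ cone is $d_jd_k/d_{j+k}$, where $d_k=\sigma_k(k/2\pi e)^{k/2}$ is strictly log-convex \cite[Lemma 2.1]{OAI} and tends to $\sqrt2$ by Stirling's formula. Hence the minimum occurs when $|j-k|\le1$, and
\[
\tfrac\pi2=\Lambda_3>\Lambda_4>\Lambda_5=\tfrac32>\dots,\qquad\Lambda_n\to\sqrt2 .
\]

We can now state the two main results.

\begin{theorem}[least area of capillary cones]\label{thm:cap}
Let $\theta\in(0,\pi)$, and let $\Omega\subset\R^{n+1}_+$ be a non-flat regular capillary cone of angle $\theta$. Then
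\begin{equation}\label{eqn:area}
\haus^{n-1}(M\cap\bS^n)\ge\Lambda_n\sigma_{n-1}/2 .
\end{equation}
If $\theta\le\pi/2$, then also
\begin{equation}\label{eqn:dens}
\Theta_V(0)\ge\Lambda_n(1-\cos\theta)/2,
\end{equation}
with strict inequality when $\theta<\pi/2$. Half of the smallest Clifford cone, with $\theta=\pi/2$, gives equality in both \eqref{eqn:area} and \eqref{eqn:dens}.
\end{theorem}

\begin{theorem}[dimension-free Weiss density gap]\label{thm:weiss}
Every non-flat one-phase cone $v$ in $\R^n$ satisfies
\[
\frac{W_v(0,1)}{\omega_n}=\frac{|\{v>0\}\cap B_1|}{|B_1|}\ge\frac{\Lambda_n}2>\frac1{\sqrt2}.
\]
\end{theorem}

\begin{remark}
The previous bound in Theorem \ref{thm:weiss} was $1/2+\eps_n$, with no control on $\eps_n$ (see \cite[Section 1.1]{FTZ}). In the other direction, \cite{FTZ} exhibits $O(k)\times O(n-k)$-invariant cones whose densities tend to approximately $0.77785$. So the infimum of the density over all non-flat one-phase cones of all dimensions lies between $0.707$ and $0.778$.
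\end{remark}

\begin{remark}
Theorem \ref{thm:cap} is sharp when the angle is allowed to vary. We do not identify the optimal cone at a \emph{fixed} angle $\theta\in[0,\pi/2)$. In particular, we do not settle the fixed-angle question of \cite{Zhu}, or the conjecture of \cite{FTZ} that the optimal one-phase cone is $O(k)\times O(n-k)$-invariant. The conformal monotonicity and the partial index classification in \cite{Zhu} are steps toward the former.
\end{remark}

\begin{remark}
The idea of the proof is to place the cone in a hyperplane of Minkowski space with slope $\cos\theta$. At $\theta=0$ this hyperplane is null, and the induced area of the graph of $v$ is its Weiss energy. For every $\theta\in[0,\pi/2]$, the boundary condition says exactly that the light rays leaving the contact line run along the wall. The null hypersurface generated by the cone therefore has slices of no larger area, and we use these to sweep out a hemisphere.

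Much of the surrounding scheme is borrowed. The use of an area-decreasing family in a min-max argument is due to Marques--Neves \cite{MN}. Boosting the graph of the signed distance to a minimal cone, the determinant bound for its slices, the gap for half-volume sets with zero centroid, and the induction on cones all appear, for closed hypersurfaces, in \cite{OAI}. We also use the main theorem of that preprint, which for $n=3$ is due to \cite{MN}. We run the min-max with the Allen--Cahn energy, following Guaraco \cite{Gu}. The new part is the treatment of the wall, uniformly down to $\theta=0$.
\end{remark}

The two theorems give explicit regularity thresholds for minimizers.

\begin{cor}[regularity and Bernstein-type theorem]\label{cor:reg}
Let $\theta\in(0,\pi/2]$.
\begin{enumerate}
\item If $\Omega$ minimizes $\cA^\theta$ near $0\in\overline M$ and $\Theta_V(0)<\Lambda_n(1-\cos\theta)/2$, then $0$ is a regular point. If $\Omega$ minimizes in all of $\R^{n+1}$, $0\in\overline M$, and $\Theta_V(0,\infty)<\Lambda_n(1-\cos\theta)/2$, then $\Omega$ is a flat cone.
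\item If $v$ minimizes $J$ near $0\in\del\{v>0\}$ and $W_v(0)<\Lambda_n\omega_n/2$, then $0$ is a regular point. If $v$ minimizes in all of $\R^n$, $0\in\del\{v>0\}$, and $W_v(0,\infty)<\Lambda_n\omega_n/2$, then $v$ is a flat cone.
\end{enumerate}
\end{cor}

\begin{proof}
In (2), a blow-up of $v$ at $0$ is a one-phase cone with the same Weiss density. It is flat by Theorem \ref{thm:weiss}, so $0$ is regular \cite{AC,VeBook}.

In (1), suppose $0$ is singular. We apply Federer's dimension reduction at singular wall points, using the compactness and $\eps$-regularity theorems of \cite{DeMa} and the monotonicity formula \cite{DEGL}. The density does not increase in this process. We obtain $k\le n$ and a non-flat minimizing cone in $\R^{k+1}_+$, of density at most $\Theta_V(0)$, whose only singular wall point is the vertex. By \cite[Theorem 1.2]{CEL1} we have $k\ge4$. Theorem \ref{thm:cap} applies to this cone even if it has interior singularities (Remark \ref{rem:sing}). Since $\Lambda_k\ge\Lambda_n$, this is a contradiction.

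For the global statements, apply the local ones to a blow-down, which must then be flat. The monotone quantity has the same limit at $0$ and at $\infty$, so the minimizer equals its blow-down.
\end{proof}

For $n\ge7$ the smallest Clifford cone is area-minimizing \cite{BDG,La}, so $\Lambda_n$ is the best angle-independent constant in (1), and $\sqrt2$ is the best one independent of both angle and dimension. Using \eqref{eqn:cel}, we also find that the curvature estimate of \cite[Theorem 1.2]{CEL2} holds all the way up to $\Lambda_n$.

\begin{cor}\label{cor:est}
For each $\Lambda<\Lambda_n$ there are $\eps,C>0$, depending only on $n$ and $\Lambda$, with the following property. Let $\theta\in(0,\pi/2]$, and let $\Omega$ be a smooth minimizer of $\cA^\theta$ in $B_1$ with $\Theta_V(x,r)\le\Lambda(1-\cos\theta)/2$ for all $x\in\del M\cap B_1$ and $r<1-|x|$. Then $|A_M|\le C\sin\theta$ on $M\cap B_{1/8}\cap\{h<\eps\}$.
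\end{cor}

\begin{proof}
Otherwise there are minimizers $\Omega_i$ of angles $\theta_i\to\theta$, and points $x_i\in M_i\cap B_{1/8}$ tending to a wall point $x$, with $\theta_i^{-1}|A_{M_i}(x_i)|\to\infty$.

If $\theta>0$, then by \cite{DeMa} a subsequence converges to a minimizer of $\cA^\theta$, with convergence of the varifolds, interfaces and contact lines. The limit is regular at $x$ by Corollary \ref{cor:reg}(1). The $\eps$-regularity theorem of \cite{DeMa} and Schauder estimates then bound $|A_{M_i}|$ near $x$, a contradiction.

If $\theta=0$, we use the point-picking in Case 1 of the proof of \cite[Theorem 1.2]{CEL2}. Without any density hypothesis, it produces rescalings of the $\Omega_i$ whose renormalized graphing functions converge to an entire minimizer $v$ of $J$, with non-empty free boundary and $D^2v\not\equiv0$ on $\{v>0\}$. By \eqref{eqn:cel}, $W_v(y,r)\le\Lambda\omega_n/2$ for all $y\in\del\{v>0\}$ and $r>0$. This contradicts Corollary \ref{cor:reg}(2).
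\end{proof}

\section{Proof of Main Theorems}

We prove both theorems together. In Theorem \ref{thm:cap} we may assume $\theta\le\pi/2$, by passing to the complement of $\Omega$. We refer to Theorem \ref{thm:weiss} as the case $\theta=0$. There we may assume $|\{v>0\}\cap B_1|<|B_1|$, since $\Lambda_n<2$.

Set $c=\cos\theta\in[0,1]$, and define an open cone in $\R^{n+1}_+=\{(x,z):z>0\}$ by
\[
E=\{(x,z):(x,z\sin\theta)\in\Omega\}\ \text{ if }\theta>0,\qquad
E=\{(x,z):0<z<v(x)\}\ \text{ if }\theta=0 .
\]
Let $F=\R^{n+1}_+\setminus\overline E$ and $\Sigma=\del E\cap\R^{n+1}_+$, and let $\nu$ be the Euclidean unit normal of $\Sigma$ pointing into $F$. Subscripts $x,z$ denote the components of a vector, and $e_z=(0,1)$.

Give $\R^{n+1,1}=\{(x,z,t)\}$ the metric $\la\cdot,\cdot\ra=|dx|^2+dz^2-dt^2$, and put
\[
\iota(x,z)=(x,z,-cz),\qquad g=\iota^*\la\cdot,\cdot\ra=|dx|^2+\sin^2\theta\,dz^2 .
\]
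If $\theta>0$ then $(\Sigma,g)$ is isometric to $M$, and if $\theta=0$ it is isometric to $\{v>0\}\subset\R^n$. In both cases the coordinates $x$ and $z$ are harmonic on $(\Sigma,g)$. Let $\Gamma=\{y\in\Sigma:g(y,y)=1\}$, and write $|\Gamma|$ for its $g$-area. Both \eqref{eqn:area} and Theorem \ref{thm:weiss} assert that
\begin{equation}\label{eqn:goal}
2|\Gamma|\ge\Lambda_n\sigma_{n-1}.
\end{equation}

The first lemma records all that \eqref{eqn:goal} requires from the boundary condition and from non-flatness.

\begin{lemma}\label{lem:wall}
Let $y\ne0$ be a wall point, and let $\phi$ be smooth near $y$ with $\phi(y)=0$.
\begin{enumerate}
\item If $y\in\overline E$ and $\phi\le0$ on $E$ near $y$, then $D_z\phi(y)\le c|D_x\phi(y)|$.
\item If $y\in\overline F$ and $\phi\ge0$ on $F$ near $y$, then $D_z\phi(y)\ge c|D_x\phi(y)|$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] There is no unit vector $\eta\in\R^n$ with $E\subset\{\eta\cdot x+cz\le0\}$ or $F\subset\{\eta\cdot x+cz\ge0\}$.
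\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Case 1: $\theta>0$.} If $y\notin\overline\Sigma$, then $D_x\phi(y)=0$ and $D_z\phi(y)$ has the required sign. If $y\in\overline\Sigma$, let $\eta$ be the outer unit normal of $S$ at $y$. The tangent cones of $E$ and $F$ at $y$ are the wedges $\{z>0,\ \eta\cdot x+cz<0\}$ and $\{z>0,\ \eta\cdot x+cz>0\}$. Hence $D\phi(y)=\alpha(\eta,c)-\beta e_z$ in (1), and $D\phi(y)=\alpha(\eta,c)+\beta e_z$ in (2), with $\alpha,\beta\ge0$. Both inequalities follow.

For (3), identify $\Gamma$ with $M\cap\bS^n$, on which linear functions satisfy $\Delta f=-(n-1)f$. Since $h>0$ on $\Gamma$, the boundary $\del\Gamma$ is non-empty. Along it $h=0$, and the outer conormal derivative of $h$ is $-\sin\theta$. Green's identity for $h$ and $\eta\cdot x$ therefore gives
\begin{equation}\label{eqn:balance}
\int_{\del\Gamma}\eta\cdot x=0 .
\end{equation}
If either inclusion in (3) holds, then $f=\sin\theta\,\eta\cdot x+\cos\theta\,h$ does not change sign on $\overline\Gamma$. By \eqref{eqn:balance}, $\del\Gamma$ lies in the connected sphere $\bS^{n-1}\cap\eta^\perp$, and so equals it. The inclusion then forces $S=\{\eta\cdot x\le0\}$. By the angle condition, $M$ is tangent to $\{f=0\}$ along its boundary, so the conormal derivative of $f$ vanishes there. Thus $(n-1)\int_\Gamma f=-\int_\Gamma\Delta f=0$. It follows that $f\equiv0$ on $\Gamma$, and $\Omega$ is flat, a contradiction.

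\textbf{Case 2: $\theta=0$.} Write $y=(x_0,0)$. If (1) fails, then near $y$ we have $\{\phi\le0\}=\{z\le\psi(x)\}$, where $\psi(x_0)=0$ and $|D\psi(x_0)|<1$. This implies $x_0\in\del\{v>0\}$ and $v\le\psi_+$ near $x_0$, contradicting \eqref{eqn:visc}.

In (2) we have $v(x_0)=0$, so $F$ contains the vertical ray over $x_0$ and $D_z\phi(y)\ge0$. If (2) fails, we can add a small multiple of $z$ to $\phi$ to arrange that $0<D_z\phi(y)<|D_x\phi(y)|$. Near $y$ we then have $\{\phi\ge0\}=\{z\ge\psi(x)\}$ with $|D\psi(x_0)|>1$. So $v\ge\psi$ near $x_0$ and $x_0\in\del\{v>0\}$, again contradicting \eqref{eqn:visc}.

For (3), put $f=-\eta\cdot x$. The two inclusions say that $v\le f_+$ and that $v\ge f_+$, respectively. Since $v$ is subharmonic, $\mu=(\Delta_{\bS^{n-1}}+n-1)v$ is a non-negative measure on $\bS^{n-1}$. It is supported in $\del\{v>0\}$ and satisfies $\int f\,d\mu=0$. Under either inclusion $f$ has one sign on $\del\{v>0\}$, so $\mu$ is supported in $\{f=0\}$. Thus $v$ is a non-negative harmonic function in each half-space $\{\pm f>0\}$. There it equals a multiple of $|f|$ plus the Poisson integral of its boundary values. These values are non-negative and one-homogeneous, so the integral converges only if they vanish. Hence $v=\alpha f_++\beta f_-$. One coefficient is zero because $|\{v>0\}\cap B_1|<|B_1|$, and the other is $1$ by \eqref{eqn:visc}. So $v$ is flat, a contradiction.
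\end{proof}

We next describe the light rays leaving $\iota\Sigma$. For $y\in\Sigma$ there is exactly one unit vector $a(y)\in\R^{n+1}$ such that $a(y)+ce_z$ is a positive multiple of $\nu(y)$, namely
\[
a=-ce_z+\Big(c\nu_z+\sqrt{c^2\nu_z^2+1-c^2}\Big)\nu .
\]
(When $c=1$ we have $\nu_z>0$.) The null vector field $\ell=(a,1)$ is normal to $\iota\Sigma$, because $\la\ell,\iota X\ra=(a+ce_z)\cdot X=0$ for $X\in T\Sigma$. Define a $g$-symmetric endomorphism $Q$ of $T\Sigma$ by
\[
g(QX,Y)=\la D_X\ell,\iota Y\ra=-\la\ell,\nabla^2\iota(X,Y)\ra ,
\]
where $\nabla^2$ is the Hessian of $(\Sigma,g)$. The coordinates are harmonic, so $\operatorname{tr}Q=0$. As $\Sigma$ is a cone, $\la\ell(y),\iota y\ra=0$ and $Q_y\,y=0$. In particular $Q$ restricts to a trace-free endomorphism of $T(r\Gamma)$ for each $r>0$.

We have $D_X\ell\in\ell^\perp=\iota T\Sigma\oplus\R\ell$. So for any smooth function $\lambda$ on an open subset of $r\Gamma$, the map $\Psi(y)=\iota y+\lambda(y)\ell(y)$ satisfies $d\Psi(X)\in\iota(I+\lambda Q)X+\R\ell$. Therefore
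\begin{equation}\label{eqn:pullback}
\la\Psi,\Psi\ra=r^2,\qquad
\la d\Psi(X),d\Psi(X)\ra=|(I+\lambda Q)X|_g^2 .
\end{equation}
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eqn:det}
I+\lambda Q\ge0\implies0\le\det(I+\lambda Q)\le1,\ \text{ with }\det=1\text{ only if }\lambda Q=0 .
\end{equation}

To assemble the rays into a graph, define for $q$ in the closed half-space
\[
T(q)=\begin{cases}
\min_{y\in\overline E}\big(-cy_z+|q-y|\big)&\text{if }q\in\overline F,\\[1mm]
\max_{y\in\overline F}\big(-cy_z-|q-y|\big)&\text{if }q\in\overline E.
\end{cases}
\]
The extrema are attained. (For the minimum with $c=1$, use that $z\le C|x|$ on $E$.) Both formulas give $-cq_z$ on $\overline E\cap\overline F$, so $T$ is well defined, $1$-Lipschitz and one-homogeneous. Moreover,
\begin{equation}\label{eqn:sign}
T(q)>-cq_z\ \text{ if }q\notin\overline E,\qquad T(q)<-cq_z\ \text{ if }q\notin\overline F .
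\end{equation}
For $c=1$ the strictness uses that $E$ is a subgraph. We extend $T$ evenly in $z$ to all of $\R^{n+1}$, and write $\cN=\graph(T)\subset\R^{n+1,1}$. Note that $\iota\Sigma\subset\cN$.

\begin{lemma}\label{lem:null}
\begin{enumerate}
\item We have $|T(q)|<|q|$ for all $q\ne0$.
\item Every $p\in\cN$ with $p_z>0$ can be written as $p=\iota y+\lambda\ell(y)$, with $y\in\Sigma$, $\lambda\in\R$ and $I+\lambda Q_y\ge0$. The segment from $\iota y$ to $p$ lies in $\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any unit vector $a$ satisfies $1-|a_z|\le|a_x|\le1$. Consequently
\begin{align}
a_z\ge0&\implies a_z+c\ge c|a_x|,\quad\text{strictly if }a_z>0,\label{eqn:up}\\
a_z\le0&\implies a_z+c\le c|a_x|,\quad\text{strictly if }a_z<0\text{ and }a+ce_z\ne0 .\label{eqn:down}
\end{align}

(1) Suppose $T(a)=1$ for a unit vector with $a_z\ge0$. For $y\in E$ and $R>0$ we have
\[
-cy_z\ge T(y)\ge R-|Ra-y| .
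\]
Letting $R\to\infty$ gives $(a+ce_z)\cdot y\le0$ on $E$. If $a_x=0$, this makes $E$ empty. If $a_x\neq0$, then by \eqref{eqn:up} it contradicts Lemma \ref{lem:wall}(3) with $\eta=a_x/|a_x|$.

Suppose instead that $T(-a)=-1$ for a unit vector with $a_z\le0$. In the same way we get $(a+ce_z)\cdot y\ge0$ on $F$. If $a_x\ne0$, then by \eqref{eqn:down} this contradicts Lemma \ref{lem:wall}(3). If $a=-e_z$ and $c<1$, it makes $F$ empty. If $a=-e_z$ and $c=1$, then $e_z\notin\overline E$, so $T(e_z)>-1$ by \eqref{eqn:sign}. Since $|T(q)|\le|q|$ and $T$ is even in $z$, this proves (1).

(2) Write $p=(q,T(q))$. If $q\in\Sigma$, take $y=q$ and $\lambda=0$.

If $q\in F$, let $y\in\overline E$ attain the minimum defining $T(q)$. By (1), $y\ne0$. Put $\lambda=|q-y|$ and $a=(q-y)/\lambda$, so that $p=\iota y+\lambda(a,1)$. The function $\phi(y')=T(q)+cy'_z-|q-y'|$ is non-positive on $E$ and vanishes at $y$. Its gradient at $y$ is $a+ce_z$, and this is non-zero by \eqref{eqn:sign}. So $y\notin E$. If $y$ were on the wall, then $a_z>0$, and \eqref{eqn:up} would contradict Lemma \ref{lem:wall}(1). Hence $y\in\Sigma$, and $a+ce_z$ is a positive multiple of $\nu(y)$. That is, $(a,1)=\ell(y)$.

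If $q\in E$, let $y\in\overline F$ attain the maximum. Put $\lambda=-|q-y|$ and $a=(q-y)/\lambda$, so that again $p=\iota y+\lambda(a,1)$. Now $\phi(y')=T(q)+cy'_z+|q-y'|$ is non-negative on $F$ and vanishes at $y\neq0$, with gradient $a+ce_z\ne0$. If $y$ were on the wall, then $a_z<0$, and \eqref{eqn:down} would contradict Lemma \ref{lem:wall}(2). As before, $y\in\Sigma$ and $(a,1)=\ell(y)$.

Since $T$ is $1$-Lipschitz, a null segment with both ends in $\cN$ lies in $\cN$. For the same reason, $y'\mapsto\la p-\iota y',p-\iota y'\ra$ is non-negative on $\Sigma$. This function vanishes at $y$, where its Hessian is $2g((I+\lambda Q)\cdot,\cdot)$. So $I+\lambda Q_y\ge0$.
\end{proof}

The graph of an entire $1$-Lipschitz function meets each timelike line exactly once. Its image under a time-orientation preserving Lorentz transformation is therefore again such a graph, and the new function depends continuously on the old one and on the transformation. For such a linear transformation $L$, define $T_L$ by $\graph(T_L)=L^{-1}\cN$. It is one-homogeneous. By Lemma \ref{lem:null}(1), every non-zero vector in $\cN$ is spacelike, so $|T_L|<1$ on $\bS^n$.

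\begin{lemma}\label{lem:slice}
Let $U_L$ be the set of $q\in\bS^n$ for which $L(q,T_L(q))$ has positive $z$-component. Then $|\nabla T_L|^2=1-T_L^2$ a.e.\ in $U_L$, and for every Borel function $f\ge0$,
\begin{equation}\label{eqn:slice}
\int_{U_L}f(T_L)\,d\haus^n\le|\Gamma|\int_{-1}^1f(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:null}(2), every point of $\cN\cap\{z>0\}$ outside the $n$-dimensional set $\iota\Sigma$ is an endpoint of a non-trivial null segment in $\cN$. Hence $|DT_L|=1$ a.e.\ in the cone over $U_L$. The first claim follows by homogeneity.

Fix $|s|<1$, and put $r=\sqrt{1-s^2}$ and $N=L(0,0,1)$. Since $N$ is timelike, $\la\ell,N\ra\ne0$. On $r\Gamma$ define
\[
\lambda(y)=-\frac{s+\la\iota y,N\ra}{\la\ell(y),N\ra},\qquad\Psi(y)=\iota y+\lambda(y)\ell(y).
\]
Then $L^{-1}\Psi$ takes values in the Euclidean space $\R^{n+1}\times\{s\}$, and by \eqref{eqn:pullback} its Jacobian is $|\det(I+\lambda Q)|$.

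Let $q\in U_L$ with $T_L(q)=s$, and let $p=L(q,s)$. Then $\la p,p\ra=r^2$ and $\la p,N\ra=-s$. So Lemma \ref{lem:null}(2) gives $p=\Psi(y)$ for some $y\in r\Gamma$ with $I+\lambda(y)Q_y\ge0$. The area formula and \eqref{eqn:det} now yield
\[
\haus^{n-1}(U_L\cap\{T_L=s\})\le(1-s^2)^{(n-1)/2}|\Gamma| .
\]
Together with the first claim and the coarea formula, this gives \eqref{eqn:slice}.
\end{proof}

The last ingredient is a version of the Solomon--Yau theorem for singular cones. The smooth statement \cite[Theorem 1.1]{OAI} is that, for $k\ge3$, a closed connected minimal hypersurface of $\bS^k$ which is not totally geodesic has area at least $\Lambda_k\sigma_{k-1}$. An integral varifold is \emph{cyclic mod $2$} if its associated mod $2$ chain has no boundary. By White \cite[Theorem 3.3]{Wh}, this property passes to limits of stationary integral varifolds. We set $\Lambda_1=\Lambda_2=2$.

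\begin{lemma}\label{lem:cone}
Let $\mathbf C$ be a stationary integral $k$-dimensional cone in $\R^{k+1}$ which is cyclic mod $2$. If $\Theta_{\mathbf C}(0)>1$, then $\Theta_{\mathbf C}(0)\ge\Lambda_k$.
\end{lemma}

\begin{proof}
For $k=1$ the cone has an even number of rays, counted with multiplicity, so its density is an integer. Let $k\ge2$ and assume the lemma for $k-1$.

Suppose some $x\ne0$ has density greater than $1$. A tangent cone at $x$ splits as $\mathbf C'\times\R$, where $\mathbf C'$ is stationary, integral and cyclic mod $2$. Then $\Theta_{\mathbf C}(0)\ge\Theta_{\mathbf C'}(0)\ge\Lambda_{k-1}\ge\Lambda_k$.

Otherwise, by Allard's theorem, the link is a smooth embedded minimal hypersurface of multiplicity one. It is connected by Frankel's theorem, and it is not an equator because $\Theta_{\mathbf C}(0)>1$. So $k\ge3$, and the smooth statement applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:cap} and \ref{thm:weiss}]
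We prove \eqref{eqn:goal} in Steps 1--3, and \eqref{eqn:dens} in Step 4.

\textbf{Step 1: the boosted family.} For $b\in\R^n$ with $|b|<1$, and for $\tau\in\R$, consider the horizontal and vertical boosts
\begin{align*}
K_b(x,z,t)&=\Big(x+\tfrac{\gamma^2}{1+\gamma}(b\cdot x)b+\gamma tb,\ z,\ \gamma(t+b\cdot x)\Big),\qquad\gamma=(1-|b|^2)^{-1/2},\\
Z_\tau(x,z,t)&=(x,\ z\cosh\tau+t\sinh\tau,\ z\sinh\tau+t\cosh\tau).
\end{align*}
Write $T_b=T_{K_b}$. If $b$ tends to a unit vector $\eta$, then
\[
\gamma^{-1}K_b(x,z,t)\to(t+\eta\cdot x)(\eta,0,1).
\]
By Lemma \ref{lem:null}(1), $(\eta,0,1)$ lies strictly above the cone $\cN$ and $-(\eta,0,1)$ lies strictly below it. Hence $T_b\to-\eta\cdot x$ pointwise, and so locally uniformly. We set $T_b=-b\cdot x$ when $|b|=1$.

For $|b|\le1$ define $T_{b,\tau}$ by $\graph(T_{b,\tau})=Z_\tau^{-1}\graph(T_b)$. The map $(b,\tau)\mapsto T_{b,\tau}\in C^0(\bS^n)$ is continuous, and
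\begin{equation}\label{eqn:family}
T_{b,\tau}=T_{K_bZ_\tau}\ \text{ if }|b|<1,\qquad
T_{b,\tau}=-\frac{b\cdot x+z\sinh\tau}{\cosh\tau}\ \text{ if }|b|=1 .
\end{equation}

Fix a small $\delta>0$, and let $C_\delta=\bS^n\cap\{z\ge2\delta\}$. We claim that there is $R>0$ such that
\begin{equation}\label{eqn:ends}
T_{b,R}<-\delta\quad\text{and}\quad T_{b,-R}>\delta\qquad\text{on }C_\delta,\text{ for all }|b|\le1 .
\end{equation}
Indeed, $|T_b(e_z)|<1$ for every $|b|\le1$, and this is uniform in $b$ by compactness. For $q\in C_\delta$ and $|s|\le\delta$ we have, uniformly as $\tau\to\pm\infty$,
\[
Z_\tau(q,s)/\cosh\tau\to(q_z\pm s)(0,1,\pm1),\qquad q_z\pm s\ge\delta .
\]
So $Z_\tau(q,s)$ lies strictly above $\graph(T_b)$ for $\tau\gg0$, and strictly below it for $\tau\ll0$. This proves \eqref{eqn:ends}. Our parameter space will be
\[
\cD=\{\xi=(b,\tau):|b|\le1,\ |\tau|\le R\}\subset\R^{n+1}.
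\]

Next, for every $\xi\in\cD$ we have $|\nabla T_\xi|^2=1-T_\xi^2$ a.e.\ on $C_\delta\cap\{|T_\xi|\le\delta\}$, and for $f\ge0$ supported in $[-\delta,\delta]$,
\begin{equation}\label{eqn:capbound}
\int_{C_\delta}f(T_\xi)\le|\Gamma|\int f\ \text{ if }|b|<1,\qquad
\int_{C_\delta}f(T_\xi)\le\frac{\sigma_{n-1}}2\int f\ \text{ if }|b|=1 .
\end{equation}
For $|b|<1$ this is Lemma \ref{lem:slice}, because the $z$-component of $K_bZ_\tau(q,s)$ is $q_z\cosh\tau+s\sinh\tau>0$. For $|b|=1$, $T_\xi$ is linear with unit gradient. Its level set $\{T_\xi=s\}\subset\bS^n$ is a round sphere of radius $\sqrt{1-s^2}$ centered at height at most $|s|<2\delta$, so at most half of it lies in $C_\delta$. The coarea formula then gives the second bound.

\textbf{Step 2: phase fields.} Let $P$ be a smooth even function with $P(w)=(1-w^2)^2/4$ for $|w|\le2$, with $P'>0$ on $(1,\infty)$, and with $P''$ equal to a positive constant for large $|w|$. Define
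\[
\cE_\eps(w)=\frac1{c_P}\int_{\bS^n}\Big(\frac\eps2|\nabla w|^2+\frac{P(w)}\eps\Big),\qquad c_P=\int_{-1}^1\sqrt{2P},
\]
on the space $H$ of functions in $W^{1,2}(\bS^n)$ that are even in $z$. By truncating the one-dimensional heteroclinic solution, we can choose smooth, odd, non-decreasing functions $\chi_\eps$, positive on $(0,\infty)$ and equal to $1$ on $[\delta,\infty)$, with
\[
\frac1{c_P}\int_\R\Big(\frac\eps2(\chi_\eps')^2+\frac{P(\chi_\eps)}\eps\Big)\to1\quad\text{as }\eps\to0 .
\]
Let $\rho:\bS^n\cap\{z\ge0\}\to C_\delta$ be the diffeomorphism that multiplies the distance to $e_z$ by a constant. It is $O(n)$-equivariant, and it tends to the identity in $C^1$ as $\delta\to0$. Define $w_\xi\in H$ as the even extension of $\chi_\eps(-T_\xi\circ\rho)$.

The map $\xi\mapsto w_\xi$ is continuous from $\cD$ to $H$. To see this, let $\xi_j\to\xi$. On $C_\delta$ the functions $\chi_\eps(T_{\xi_j})$ converge uniformly, and so do the lengths of their gradients, which equal $\chi_\eps'(T_{\xi_j})(1-T_{\xi_j}^2)^{1/2}$ a.e. Weak convergence together with convergence of norms gives strong convergence in $W^{1,2}$.

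Given $\kappa>0$, choose first $\delta$ and then $\eps$ small. By \eqref{eqn:capbound}, \eqref{eqn:ends} and continuity,
\begin{equation}\label{eqn:energy}
\max_{\cD}\cE_\eps(w_\xi)\le2(1+\kappa)|\Gamma|,\qquad
\max_{\del\cD}\cE_\eps(w_\xi)\le(1+\kappa)\sigma_{n-1}.
\end{equation}

Define $\Phi:H\to\R^{n+1}$ by $\Phi(w)=\big(\int_{\bS^n}xw,\int_{\bS^n}w\big)$. We claim that
\begin{equation}\label{eqn:degree}
\Phi(w_\xi)\cdot\xi>0\quad\text{for all }\xi\in\del\cD .
\end{equation}
If $\tau=\pm R$ this is clear, since $w_\xi\equiv\pm1$. If $|b|=1$, then by \eqref{eqn:family} we can write $w_\xi=\chi_\eps(\alpha+\beta)$. Here $\alpha$ is odd in $x$ and has the sign of $b\cdot x$, while $\beta$ is even in $x$ and has the sign of $\tau$. Averaging over $x\mapsto-x$ gives
\[
2\Phi(w_\xi)\cdot\xi=\int_{\bS^n}(b\cdot x)\big[\chi_\eps(\beta+\alpha)-\chi_\eps(\beta-\alpha)\big]
+\int_{\bS^n}\tau\big[\chi_\eps(\alpha+\beta)-\chi_\eps(\alpha-\beta)\big].
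\]
Both integrands are non-negative. The first is positive a.e.\ if $\tau=0$, and the second is positive near $e_z$ if $\tau\ne0$. This proves \eqref{eqn:degree}.

\textbf{Step 3: min-max.} Let $m_*$ be the infimum of the perimeters of sets $G\subset\bS^n$ with $\haus^n(G)=\sigma_n/2$ and $\int_Gq\,d\haus^n(q)=0$. It is attained, by BV compactness, and no hemisphere is admissible. So $m_*>\sigma_{n-1}$, by the spherical isoperimetric inequality and its equality case. From now on take $\kappa$ so small that $(1+\kappa)\sigma_{n-1}<m_*$.

Let $m_\eps$ be the infimum of $\max_\cD\cE_\eps(w'_\xi)$ over all continuous maps $w':\cD\to H$ that agree with $w$ on $\del\cD$. By \eqref{eqn:degree} and Brouwer's theorem, every such family contains a zero of $\Phi$.

By Modica's theorem \cite{Mo}, any functions with bounded $\cE_\eps$ subconverge in $L^1$, as $\eps\to0$, to $2\cdot1_G-1$ for some set $G$ whose perimeter is at most the lower limit of the energies. If the functions are even in $z$ and are zeros of $\Phi$, then $G$ is admissible for $m_*$. Therefore
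\begin{equation}\label{eqn:width}
m_*\le\liminf_{\eps\to0}m_\eps\le\limsup_{\eps\to0}m_\eps\le2(1+\kappa)|\Gamma| .
\end{equation}

By \eqref{eqn:energy} and \eqref{eqn:width}, $m_\eps>\max_{\del\cD}\cE_\eps(w_\xi)$ for small $\eps$. The functional $\cE_\eps$ is $C^1$ and coercive, and it satisfies the Palais--Smale condition because $P'$ is Lipschitz. So $m_\eps$ is a critical value of $\cE_\eps$ on $H$, by the minimax principle \cite[Theorem 2.9]{Wi}. By reflection invariance, the corresponding critical point solves the Allen--Cahn equation on all of $\bS^n$. It takes values in $[-1,1]$ by the maximum principle.

We now apply the theorem of Hutchinson--Tonegawa \cite[Theorem 1]{HT} (see \cite[Appendix B]{Gu} for the Riemannian setting). Along a sequence $\eps\to0$, these solutions give a stationary integral $(n-1)$-varifold in $\bS^n$ of mass $m=\lim m_\eps$. Up to a null set, its multiplicity is odd exactly on the reduced boundary of the limiting phase. The cone over this varifold is stationary and cyclic mod $2$, and its density is $m/\sigma_{n-1}\ge m_*/\sigma_{n-1}>1$. Lemma \ref{lem:cone} and \eqref{eqn:width} give
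\[
\Lambda_n\sigma_{n-1}\le m\le2(1+\kappa)|\Gamma| .
\]
Letting $\kappa\to0$ proves \eqref{eqn:goal}, and with it \eqref{eqn:area} and Theorem \ref{thm:weiss}.

\textbf{Step 4: the wet region.} Let $0<\theta\le\pi/2$. We claim that
\begin{equation}\label{eqn:wet}
\haus^{n-1}(S\cap\bS^{n-1})<|\Gamma| .
\end{equation}
To prove this we slice $\cN$ by the null hyperplane $\{t=-z\}$, on which the induced metric is $|dx|^2$.

Let $x$ be a unit vector in the interior of $S$. Then $T(x,0)<0$ by \eqref{eqn:sign}. On the other hand $T(x,z)+z>0$ for large $z$, because $T(e_z)>-1$. So $p=(x,z,-z)\in\cN$ for some $z>0$. Since $\la p,p\ra=1$, Lemma \ref{lem:null}(2) gives $p=\iota y+\lambda\ell(y)$ with $y\in\Gamma$ and $I+\lambda Q_y\ge0$. Adding the $z$- and $t$-components of this identity, we find that $a_z(y)\ne-1$ and
\[
\lambda=\lambda(y):=-\frac{(1-c)y_z}{1+a_z(y)}<0 .
\]
Let $\Gamma'\subset\Gamma$ be the set where $a_z\ne-1$ and $I+\lambda(y)Q_y\ge0$. By \eqref{eqn:pullback}, \eqref{eqn:det} and the area formula,
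\[
\haus^{n-1}(S\cap\bS^{n-1})\le\int_{\Gamma'}\det(I+\lambda Q)\le|\Gamma| ,
\]
and equality forces $Q\equiv0$. The null vector $\ell$ is not orthogonal to the spacelike hyperplane $\iota\R^{n+1}$, so $Q$ is a non-zero multiple of the shape operator of $M$. Equality would therefore make $M$ a union of half-hyperplanes. Any two of these meet in the wall away from the origin, so $\Omega$ would be flat. This proves \eqref{eqn:wet}.

Combining \eqref{eqn:wet} with \eqref{eqn:goal}, we conclude that
\[
\Theta_V(0)=\frac{|\Gamma|-c\,\haus^{n-1}(S\cap\bS^{n-1})}{\sigma_{n-1}}\ge\frac{(1-c)|\Gamma|}{\sigma_{n-1}}\ge\Lambda_n\frac{1-c}2 ,
\]
and the first inequality is strict if $c>0$. Finally, a coordinate hyperplane meets a Clifford cone orthogonally and bisects it, which gives the stated case of equality.
\end{proof}

\begin{remark}\label{rem:sing}
The bounds \eqref{eqn:area} and \eqref{eqn:dens} also hold for a non-flat minimizing cone that is only assumed smooth near the wall, away from the origin. Its interior singular set has codimension at least $7$ in $M$, and so does not contribute to any of the areas above. Interior smoothness enters in just two further places. The integrations by parts in Lemma \ref{lem:wall} are first variation identities for rotations and translations, and they hold because $M$ is stationary. In Lemma \ref{lem:null}(2) with $\lambda\ne0$, the interface lies on one side of the smooth hypersurface $\{\phi=0\}$ near $y$. Its tangent cone at $y$ is then an area-minimizing cone contained in a half-space, hence a hyperplane, and so $y$ is a regular point.
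\end{remark}

\end{document}
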